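# The Jerison–Kenig theorem for the fractional Laplacian and general stable operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Sobolev spaces in which the Dirichlet problem for the fractional Laplacian is well posed on every bounded Lipschitz domain. This is the nonlocal counterpart of the theorem of Jerison and Kenig. For $n\ge3$ the same range is valid and sharp for each symmetric stable operator, including those for which Harnack's inequality fails. We also treat nonsymmetric operators, with the sharp range for $p=2$, and characterize the range on each individual Lipschitz domain. Finally, for the fractional Laplacian, we show that $u/d^s$ is an $A_\infty$ weight with reverse Hölder exponent above $2$, uniformly on surfaces parallel to the boundary.

## 1. Introduction

Let $n\ge2$ and $0<s<1$. A *stable operator* is a Fourier multiplier $L=a(D)$ such that $\mathbb E e^{i\xi\cdot X_\theta}=e^{-\theta a(\xi)}$ for a Lévy process $(X_\theta)_{\theta\ge0}$, and
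$$a(\lambda\xi)=\lambda^{2s}a(\xi)\quad(\lambda>0),\qquad \operatorname{Re}a(\xi)\ge c|\xi|^{2s}.$$
Examples are $(-\Delta)^s$ and $\sum_i(-\partial_i^2)^s$. No regularity of the Lévy measure is assumed. Put
$$\kappa=\tfrac1\pi\max|\arg a|\in[0,\tfrac12),\qquad \gamma=s-\kappa .$$
Thus $L$ is symmetric exactly when $\kappa=0$. We assume $\gamma>0$, which only excludes processes with a monotone one-dimensional projection.

Let $A^t$ denote either the Bessel potential space $H^{t,p}(\mathbb R^n)$, $1<p<\infty$, or the Besov space $B^t_{p,q}(\mathbb R^n)$, $1\le p,q\le\infty$. Write $A^t_{\overline\Omega}$ for its elements supported in $\overline\Omega$, and $A^t(\Omega)$ for the space of restrictions to $\Omega$. The Dirichlet problem is *well posed in $A^t$* if
$$L:A^t_{\overline\Omega}\longrightarrow A^{t-2s}(\Omega)$$
is an isomorphism.

### Previous results

For the Laplacian on Lipschitz domains, Jerison and Kenig [JK] found the sharp range of $(t,p)$.

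For nonlocal operators on smoother or flat domains there is an extensive theory: Grubb [Gr] for smooth domains, Abels–Grubb [AG] and Dong–Ryu [DR] for $C^{1,\alpha}$ domains, and Byun–Kim–Song [BKS] for Reifenberg flat domains. Boundary regularity for nonsymmetric operators on $C^{1,\alpha}$ domains is in [DRSV].

On general Lipschitz domains, the best results I know are these.

* Borthagaray and Nochetto [BN] proved an $L^2$-based shift theorem for $(-\Delta)^s$. It gives the case $p=2$, $|t-s|<\frac12$.
* Colombo, Fernández-Real and Ros-Oton [CFR] proved an $L^2$ estimate for $u/d^s$ on parallel surfaces, for symmetric kernels comparable to that of $(-\Delta)^s$. They deduced reverse Hölder inequalities for $s$-harmonic measure with respect to a volume measure on $\Omega^c$.
* Ma and Yang [MY] proved $L^q\to W^{t,p}$ estimates for $(-\Delta)^s$ when $s\le t<\min\{2s,s+\frac12\}$, with the optimal universal range of $p$. These are the analogue of Dahlberg's estimates for Green potentials. They concern Lebesgue data and do not give an isomorphism.

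### New results

Put $\sigma=\frac1p-\frac12$ and $N=\min\{n,1+2\gamma\}$, and consider the conditions
$$\text{(H1)}\quad |t-s-\sigma|<\tfrac12-\kappa,\qquad\qquad\text{(H2)}\quad |t-s-N\sigma|\le\tfrac12-\kappa .$$

**Theorem A.**

1. *If (H1) and (H2) hold, the problem is well posed in $A^t$ on every bounded Lipschitz domain. When $n=2$, $\gamma>\frac12$ and $L\ne(-\Delta)^s$, we require strict inequality in (H2).*
2. *Let $1<p,q<\infty$. Suppose that $L=(-\Delta)^s$, or that $L$ is symmetric and $n>1+2s$. If (H1) or (H2) fails, well-posedness fails on some bounded Lipschitz domain.*
3. *On bounded convex or $C^1$ domains, (H1) alone suffices. For $1<p,q<\infty$ it is necessary on every bounded $C^1$ domain.*

Setting $s=1$ and $\kappa=0$ gives the universal range of [JK]. The universal range of [MY] follows by Sobolev embedding. Here are three special cases, each asserting validity on all bounded Lipschitz domains.

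* For symmetric $L$ and $n\ge3$, the Calderón–Zygmund estimate $W^{-s,p}\to W^{s,p}$ holds exactly when $\frac{2s+1}{s+1}\le p\le\frac{2s+1}{s}$.
* For symmetric $L$, $n\ge3$ and $p>1$, maximal regularity $L^p\to H^{2s,p}$ holds exactly when $p<\frac1s$ and $p\le1+\frac1{2s}$.
* For every $L$, well-posedness in $H^{t,2}$ holds exactly when $|t-s|<\frac12-\kappa$.

The next theorem describes the range on a given domain. Let $\Omega$ be a bounded open set satisfying
$$|B(x,r)\setminus\Omega|\ge cr^n\qquad(x\notin\Omega,\ r>0).\tag{E}$$
Put $d(x)=\operatorname{dist}(x,\Omega^c)$, and let $G$ be the Green operator of $L$ in $\Omega$. Let $w_{z,r}$ be the torsion function of $\Omega\cap B(z,r)$: it solves $Lw=1$ there and vanishes elsewhere. Define $T(p)$ as the supremum of those $t$ for which, with some constant $C$,
$$\|w_{z,r}\|_{L^p(\{d\le h\})}\le Cr^{2s+n/p}(h/r)^t\qquad(z\in\mathbb R^n,\ 0<h\le r\le1).\tag{1.1}$$
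A star denotes the corresponding object for $L^*=\bar a(D)$. Set
$$I_p=\big(2s-T^*(p'),\ T(p)\big).$$

**Theorem B.** *The interval $I_p$ is nonempty for $1\le p\le\infty$.*

1. *The estimate $\|Gf\|_{B^t_{p,q}}\le C\|f\|_{B^{t-2s}_{p,q}}$ holds for $t\in I_p$ and fails for $t\notin\overline{I_p}$.*
2. *If $\Omega$ is Lipschitz, the problem is well posed in $A^t$ for $t\in I_p$. If $1<p,q<\infty$, it is well posed for no other $t$.*

In [JK], the range for smooth domains persists on each Lipschitz domain for $p$ near $2$. We prove this for $(-\Delta)^s$ through a surface form of Dahlberg's theorem. It goes beyond the exponent $2$ obtained in [CFR] for the question, raised in [FR], of $L^p$ estimates for $u/d^s$.

**Theorem C.** *Let $L=(-\Delta)^s$ and $D=\{x_n>\phi(x')\}$, where $\phi$ is $M$-Lipschitz and $\phi(0)=0$. There are $p_0>2$, $r_0>0$ and $C$, depending only on $n,s,M$, with the following property. Let $u\ge0$ on $\mathbb R^n$ be $s$-harmonic in $D\cap B_1$, continuous in $B_1$ and zero on $B_1\setminus D$. Put*
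$$k_\varepsilon(x')=\varepsilon^{-s}u(x',\phi(x')+\varepsilon).$$
*Then for every cube $Q\subset\{|x'|<r_0\}$ with centre $x_Q$ and side $\ell\ge\varepsilon$,*
$$\big(\operatorname{avg}_Qk_\varepsilon^{p_0}\big)^{1/p_0}\le Ck_\ell(x_Q)\le C^2\operatorname{avg}_Qk_\varepsilon .$$
*Consequently, each bounded Lipschitz domain has a $p_0>2$ such that $I_p=(s-1+\frac1p,\ s+\frac1p)$ for $p_0'\le p\le p_0$.*

We do not claim that (H2) is sharp outside the cases of Theorem A(2), and Theorem C is proved only for the fractional Laplacian.

**Sources of ideas.** Characterizing a global estimate by a local one is in the spirit of Shen [Sh]. Section 5 combines Savaré's translation argument [Sa, BN] with Stein's method of analytic families. The domains in Section 6 are those of [MY]. Section 7 uses a logarithmic comparison in the spirit of Feneuil [Fe], the Dahlberg–Kenig–Stein change of variables, and an integration by parts familiar from Kenig–Pipher [KP].

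## 2. Preliminaries

Let $\Delta_j$, $j\ge0$, be the usual inhomogeneous Littlewood–Paley operators. Put $g^\sharp(x)=\sup_{|y-x|\le2}|g(y)|$.

### The operator

The Lévy measure $\nu$ satisfies $\nu(|y|>R)=c_0R^{-2s}$ with $c_0>0$. Write $L=L_{\le R}+L_{>R}$, where
$$L_{>R}g(x)=\int_{|y|>R}\big(g(x)-g(x+y)\big)\,\nu(dy).$$
Then $L_{\le R}g(x)$ depends only on $g$ in $\overline B(x,R)$, and $L_{\le R}$ maps $W^{2,p}$ to $L^p$. By scaling, $L$ maps $B^t_{p,q}$ to $B^{t-2s}_{p,q}$.

For $\psi\in C_c^\infty(\mathbb R^n\setminus\{0\})$ and $0\le b<2s$,
$$\mathcal F^{-1}(\psi a^{\pm1})\in L^1\big((1+|x|)^b\,dx\big).\tag{2.1}$$
For the plus sign this follows from the splitting. For the minus sign, apply Wiener's lemma in this weighted convolution algebra.

Summing dyadically, and using (2.1) also for $\xi_i\psi$, we see that the kernels of $(a/|\xi|^{2s})^{\pm1}$ satisfy Hörmander's integral condition. These symbols are therefore $L^p$ multipliers for $1<p<\infty$, and
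$$\|u\|_{H^{t,p}}\approx\|Lu\|_{H^{t-2s,p}}+\|\Delta_0u\|_p .\tag{2.2}$$

### The process

Let $\mathsf p_\theta$ be the density of $X_\theta$. Separating small and large jumps writes $\mathsf p_1$ as a Schwartz function convolved with a compound Poisson law. Hence
$$\int(1+|x|)^b\,\mathsf p_1^\sharp(x)\,dx<\infty\qquad(b<2s).\tag{2.3}$$

Also $\mathsf p_1(0)>0$. Indeed, $\bigcup_\theta\{\mathsf p_\theta>0\}$ is an open cone closed under addition, so it is convex. If it missed $0$, it would lie in a half-space $\{x\cdot e>0\}$. Then $e\cdot X$ would be a stable subordinator and $|\arg a(e)|=\pi s$, contradicting $\gamma>0$.

Let $\tau_U$ be the exit time from an open set $U$, and
$$G_Uf(x)=\mathbb E_x\int_0^{\tau_U}f(X_\theta)\,d\theta,\qquad G=G_\Omega .$$
For bounded $U$ we use Dynkin's formula and Hunt's duality [Be]:
$$G_ULv(x)=v(x)-\mathbb E_xv(X_{\tau_U})\quad(v\in C_b^2),\qquad \int g\,G_Uf=\int f\,G_U^*g .$$
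In particular, $GLv=v$ for $v\in C_c^\infty(\Omega)$, and $LGf=f$ in $\Omega$ for bounded $f$.

We also use a classical one-dimensional fact ([Si] with Zolotarev's formula; see also [DRSV]). For a unit vector $e$, let $\gamma_e=s+\frac1\pi\arg a(e)$. Then $\gamma_e<2s$, $\min_e\gamma_e=\gamma$, and
$$(e\cdot X_\theta)_+^{\gamma_e},\ \text{ stopped on leaving }\{x\cdot e>0\},\ \text{ is a martingale.}\tag{2.4}$$

### Three lemmas

The first lemma replaces the boundary Harnack principle.

**Lemma 1.** *Let $U\subset B(z,1)$ be open and $w=G_U1$. For $x\in B(z,\frac12)$,*
$$\mathbb P_x\big(X_{\tau_U}\notin B(z,1)\big)\approx w(x).\tag{2.5}$$
*Suppose also that $u=0$ on $B(z,1)\setminus U$ and $u(x)=G_Uf(x)+\mathbb E_xu(X_{\tau_U})$. Then $|u|\le C\mathcal M(z)\,w$ on $B(z,\frac12)$, where*
$$\mathcal M(z)=f^\sharp(z)+u^\sharp(z)+\int_{|y|>1}u^\sharp(z+y)\,\nu(dy).$$

*Proof.* For the upper bound in (2.5), apply Dynkin's formula to a smooth $v\ge0$ that vanishes on $B(z,\frac12)$ and equals $1$ off $B(z,1)$. The lower bound holds because jumps longer than $2$ occur at a fixed positive rate.

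For the second assertion, $|G_Uf|\le f^\sharp(z)w$. Exits into $B(z,1)$ contribute nothing to $\mathbb E_xu(X_{\tau_U})$. Exits into $\overline B(z,2)\setminus B(z,1)$ contribute at most $Cu^\sharp(z)w$, by (2.5). Every other exit is by a jump longer than $1$ from $\overline B(z,1)$. The compensation formula bounds their contribution by $w$ times the last term of $\mathcal M(z)$. ∎

Applied to $u=G1$ at a fixed small scale, Lemma 1 shows that it suffices to check (1.1) for small $r$.

**Lemma 2.** *Under (E), there is $\beta\in(0,2s)$ such that*
$$G1_{\{d\le R\}}\le CR^{2s-\beta}\min\{d,R\}^\beta\qquad(R>0).$$
*If $\Omega$ is convex or $C^1$, every $\beta\in(0,\gamma)$ works.*

*Proof.* Write $g=G1_{\{d\le R\}}$. By (E) and $\mathsf p_1(0)>0$, there are $M_0,c>0$ such that
$$\mathbb P_x(X_\theta\notin\Omega)\ge c\quad\text{whenever }\theta\ge(M_0d(x))^{2s}.$$
The Markov property at the entrance time into $\{d\le R\}$ gives $\|g\|_\infty\le(M_0R)^{2s}+(1-c)\|g\|_\infty$. Thus $g\le CR^{2s}$.

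For a bounded measurable function $M(x)\ge M_0$, define
$$\Pi v(x)=\mathbb E_x[v(X_\theta);\ \tau_\Omega>\theta],\qquad\theta=(M(x)d(x))^{2s}.$$
Then $\Pi1\le1-c$ and $g-\Pi g\le C\min\{d,R\}^{2s}\le CR^{2s-\beta}d^\beta$. By iteration, it suffices to arrange
$$\sup_\Omega\ \Pi(d^\beta)/d^\beta<1.\tag{2.6}$$
For $M=M_0$, this ratio is at most $1-c+\mathbb E_0[(1+M_0|X_1|)^\beta-1]$. This proves (2.6) for small $\beta$.

Now let $\Omega$ be convex or $C^1$, and let $\beta<\gamma$. Translate and rescale so that a boundary point nearest to $x$ is $0$ and $x=e$ is a unit vector. Given a large $K$, if the original $d(x)$ is small enough, then
$$\Omega\cap B_{3K}\subset H:=\{y\cdot e>-1\},\qquad d(y)\le1+y\cdot e\ \text{ on }\Omega\cap B_K.$$
With $\theta=M^{2s}$ and $Y=1+e\cdot X_\theta$, the ratio in (2.6) is at most
$$\mathbb E_e[Y^\beta;\ \tau_H>\theta]+\mathbb E_e\Big[|X_\theta|^\beta;\ \sup_{[0,\theta]}|X|\ge K\Big].$$
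The density of $Y$ is at most $C/M$. Splitting at $Y=\Lambda\ge1$ and using (2.4), we bound the first term by $4\Lambda^{\beta-\gamma}+C\Lambda^{1+\beta}/M$. Choose $\Lambda$, then $M$, then $K$ large. The ratio is then at most $\frac12$ whenever $d(x)\le d_0$, for some $d_0>0$. For $d(x)>d_0$ take a larger constant $M$, using $\sup_x\mathbb P_x(\tau_\Omega>\theta)\to0$ as $\theta\to\infty$. ∎

Fix a $\beta$ valid for both $L$ and $L^*$. If $B(z,r)$ meets $\{d\le r\}$, then $w_{z,r}\le G1_{\{d\le3r\}}$. Hence $T(\infty)\ge\beta$. By duality,
$$\|w_{z,r}\|_{L^1(\{d\le h\})}\le\int_{B(z,r)}G^*1_{\{d\le h\}}\le Cr^nh^{2s},$$
so $T(1)\ge2s$. Hölder's inequality shows that $T$ is concave in $1/p$. Therefore
$$T(p)\ge\frac{2s}p+\frac\beta{p'}.\tag{2.7}$$
The same holds for $T^*$, so $I_p$ is nonempty.

**Lemma 3 (Hardy's inequality).** *Assume (E), with $\Omega$ possibly unbounded. If $t>0$ and $u\in B^t_{p,\infty}$ vanishes a.e. off $\Omega$, then*
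$$\|u\|_{L^p(\{d\le h\})}\le Ch^t\|u\|_{B^t_{p,\infty}}\qquad(0<h\le1).$$

*Proof.* Fix an integer $m>t$. Splitting at frequency $1/h$ gives $u=u_1+u_2$ with
$$\|u_1\|_p+h^m\|\nabla^mu_2\|_p\le Ch^t\|u\|_{B^t_{p,\infty}}.$$
On a ball $B$ of radius $2h$ centred in $\Omega^c$, (E) and Poincaré's inequality give
$$\|u_2\|_{L^p(B)}\lesssim\|u_2\|_{L^p(B\setminus\Omega)}+h^m\|\nabla^mu_2\|_{L^p(B)}.$$
Use $u_2=-u_1$ off $\Omega$, and sum over a cover with bounded overlap. ∎

## 3. Proof of Theorem B(1)

We first pass from the torsion function to data localized in frequency.

**Lemma 4.** *Let $t_0=(2s-\beta)/p$ and $t_0<t<T(p)$. For $k\ge0$ and $h>0$,*
$$\|G\Delta_kf\|_{L^p(\{d\le h\})}\le C2^{-2sk}(2^kh)^t\|\Delta_kf\|_p .$$

*Proof.* Write $f$ for $\Delta_kf$, and dilate by $2^k$, so that $\hat f$ is supported in $\{|\xi|\le2\}$. The constants in Lemma 2 and (1.1) are unchanged, and $\|f^\sharp\|_p\lesssim\|f\|_p$. Put $u=Gf$ and
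$$\|g\|_*=\sup_{R\ge1}R^{-t_0}\|g\|_{L^p(\{d\le R\})}.$$

*Step 1: $\|u\|_*\lesssim\|f\|_p$.* For $k=0$ this holds because $\Omega$ is bounded and $\|f\|_\infty\lesssim\|f\|_p$. For $k\ge1$, (2.1) gives $f=L(\psi*v)$, with a fixed Schwartz function $\psi$ and $\|v\|_p\lesssim\|f\|_p$. By Dynkin's formula, the map $v\mapsto GL(\psi*v)$ is bounded on $L^\infty$, uniformly in $k$.

Now let $v\in L^1$. Choose a smooth $\chi$ with uniformly bounded derivatives, equal to $1$ on $\{d\le\frac13\}$ and to $0$ on $\{d\ge1\}$. The function $(1-\chi)(\psi*v)$ belongs to $C_c^\infty(\Omega)$, so $GL$ fixes it. For $W=\chi\,(\psi*v)$, duality and Lemma 2 give
$$\|GLW\|_{L^1(\{d\le R\})}\le CR^{2s-\beta}\int|LW|\,d^\beta\le CR^{2s-\beta}\|v\|_1 .$$
In the last step, $L_{\le1}W$ is supported in $\{d\le2\}$. For $L_{>1}W$ we used that $W(x+y)\ne0$ implies $d(x)\le1+|y|$, and that $\beta<2s$. The Riesz–Thorin theorem completes Step 1, which proves the lemma for $h\ge1$.

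*Step 2: local suprema.* The Markov property at time $1$ gives
$$u^\sharp(x)\le\int_0^1\mathbb E_xf^\sharp(X_\theta)\,d\theta+\int\mathsf p_1^\sharp(y)\,|u(x+y)|\,dy .$$
We have $\|g(\cdot+y)\|_*\le(1+|y|)^{t_0}\|g\|_*$ and $t_0<2s$. So (2.3) and Step 1 give $\|u^\sharp\|_*\lesssim\|f\|_p$. For the same reason, the function $\mathcal M$ of Lemma 1 satisfies $\|\mathcal M\|_*\lesssim\|f\|_p$.

*Step 3.* For $h\le1$, Lemma 1 and (1.1) give
$$\|u\|_{L^p(B(z,1/2)\cap\{d\le h\})}\le Ch^t\mathcal M(z)1_{\{d(z)\le2\}} .$$
Take the $L^p$ norm in $z$. ∎

Fix $\varphi\in C_c^\infty(B_1)$ such that $\hat\varphi\ne0$ on $\{\frac12\le|\xi|\le2\}$ and $\hat\varphi$ vanishes at $0$ to an order $m>|t|+2$. Put $\varphi_j=2^{jn}\varphi(2^j\cdot)$ for $j\ge1$. Then
$$\|\varphi_j*g\|_p+2^{-j}\|\nabla\varphi_j*g\|_p\le C\sum_k2^{-m|j-k|}\|\Delta_kg\|_p.\tag{3.1}$$

The next lemma converts boundary decay into smoothness, at every order.

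**Lemma 5.** *Let $t>0$, $u\in L^p$, and $Lu=f$ in $\Omega$. Then $\|u\|_{B^t_{p,\infty}}\le CS$, where*
$$S=\|f\|_{B^{t-2s}_{p,\infty}}+\sup_{h>0}h^{-t}\|u\|_{L^p(\{d\le h\})}.$$

*Proof.* Put $b_j=\|\Delta_ju\|_p$. Since $\Omega$ is bounded, $b_0\le CS$. For $j\ge1$ and $h=2^{-j}$, (2.1) gives
$$b_j\le Ch^{2s}\|L(\varphi_j*u)\|_p .$$
On $\{d>h\}$ we have $L(\varphi_j*u)=\varphi_j*f$. On $\{d\le h\}$ write, for $M\ge1$,
$$L(\varphi_j*u)=(L_{\le Mh}\varphi_j)*u+L_{>Mh}(\varphi_j*u).$$
The first kernel has $L^1$ norm at most $C_Mh^{-2s}$ and involves only the values of $u$ on $\{d\le(M+2)h\}$. The operator $L_{>Mh}$ has norm at most $C(Mh)^{-2s}$ on $L^p$. By (3.1),
$$b_j\le C_MS2^{-jt}+CM^{-2s}\sum_k2^{-m|j-k|}b_k .$$
Multiply by $2^{t\min\{j,J\}}$ and take the supremum in $j$, which is finite. For $M$ large, independently of $J$, the last term is absorbed. Let $J\to\infty$. ∎

**Sufficiency.** By (2.7), $t_0<T(p)$. Lemmas 4 and 5 therefore give
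$$\|\Delta_jG\Delta_k\|_{p\to p}\lesssim2^{-2sk-t(j-k)}\qquad(j\ge k,\ t<T(p)).$$
Apply this to $L^*$, $p'$ and $2s-t$, and take adjoints. We obtain the same bound for $j\le k$ and $t>2s-T^*(p')$. Since $I_p$ is open, each $t\in I_p$ has an $\epsilon>0$ with
$$2^{jt}\|\Delta_jG\Delta_kf\|_p\lesssim2^{-\epsilon|j-k|}\,2^{k(t-2s)}\|\Delta_kf\|_p .$$
By Young's inequality, $Gf:=\sum_kG\Delta_kf$ is bounded from $B^{t-2s}_{p,q}$ to $B^t_{p,q}$. It agrees with the Green operator on $C_b^\infty$.

**Necessity.** Let $t>T(p)$. We show that even the estimate
$$\|Gf\|_{B^t_{p,\infty}}\le C\|f\|_{B^{t-2s}_{p,1}},\qquad f\in C_c^\infty(\mathbb R^n),\tag{3.2}$$
fails. Take $f=\eta((\cdot-z)/r)$, where $\eta\in C_c^\infty$ and $\eta\ge1_{B_1}$. By (2.7), $t>0$ and $t-2s>-n/p'$. Hence $\|f\|_{B^{t-2s}_{p,1}}\lesssim r^{n/p+2s-t}$ for $r\le1$. Since $w_{z,r}\le Gf$, (3.2) and Lemma 3 would give (1.1), a contradiction. The case $t<2s-T^*(p')$ follows by duality. ∎

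## 4. Proof of Theorem B(2)

Let $\Omega$ be Lipschitz and $t\in I_p$.

**Bessel potential spaces.** We show that $G$ maps $H^{t-2s,p}$ to $H^{t,p}$. By duality we may assume $p\ge2$. Let $f\in C_c^\infty$, $u=Gf$ and $g=Lu$. Since $H^{t-2s,p}\subset B^{t-2s}_{p,p}$, part (1) gives
$$\|u\|_{B^t_{p,p}}+\|g\|_{B^{t-2s}_{p,p}}\lesssim\|f\|_{H^{t-2s,p}}.\tag{4.1}$$
By (2.2) and the characterization by local means [Tr], it suffices to bound the $L^p$ norm of
$$\Big(\sum_{j\ge1}4^{j(t-2s)}|\varphi_j*g|^2\Big)^{1/2}.$$
On $\{d>2^{-j}\}$ we have $\varphi_j*g=\varphi_j*f$, so these parts contribute at most $C\|f\|_{H^{t-2s,p}}$. Up to a null set, the remaining region is the union over $i\in\mathbb Z$ of
$$E_{j,i}=\{d\le2^{-j}\}\cap\{2^{i-j}\le\operatorname{dist}(\cdot,\partial\Omega)<2^{i-j+1}\}.$$

For $i\le1$, the one-dimensional Sobolev inequality on vertical segments in the boundary charts gives
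$$\|\varphi_j*g\|_{L^p(E_{j,i})}\lesssim2^{i/p}\big(\|\varphi_j*g\|_p+2^{-j}\|\nabla\varphi_j*g\|_p\big).$$
For $i\ge2$, the set $E_{j,i}$ lies outside $\Omega$, and $\varphi_j*u$ vanishes within distance $R=2^{i-j-1}$ of it. There $\varphi_j*g=L_{>R}(\varphi_j*u)$, so
$$\|\varphi_j*g\|_{L^p(E_{j,i})}\lesssim2^{2s(j-i)}\|\varphi_j*u\|_p .$$

For fixed $i$ the sets $E_{j,i}$ are disjoint, so on them the $\ell^2$ sum in $j$ equals the $\ell^p$ sum. By (3.1) and (4.1), their contribution is at most $C\min\{2^{i/p},2^{-2si}\}\|f\|_{H^{t-2s,p}}$. This is summable in $i$.

**Isomorphism.** Take $\epsilon>0$ with $t-\epsilon\in I_p$. For $f\in A^{t-2s}$, the series for $Gf$ converges in $B^{t-\epsilon}_{p,1}$. Hence $Gf\in A^t_{\overline\Omega}$ and $LGf=f$ in $\Omega$.

By a partition of unity, inward translation and mollification, each $u\in A^t_{\overline\Omega}$ is a limit in $B^{t-\epsilon}_{p,1}$ of functions in $C_c^\infty(\Omega)$. Hence $GLu=u$. Translating outward shows in the same way that $Gf=0$ whenever $f|_\Omega=0$. So $G$ induces a two-sided inverse of $L$.

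**Converse.** Let $1<p,q<\infty$, and suppose that the problem is well posed for some $t\ge T(p)$. The spaces $A^t(\Omega)$ form a complex interpolation scale in $t$ [Ry, Tr]. By duality, so do the spaces $A^t_{\overline\Omega}$. Invertibility is an open condition on such scales [Sn], so we may assume $t>T(p)$.

For $f\in C_c^\infty$, the solution in $A^t_{\overline\Omega}$ equals $Gf$, by uniqueness at a lower order in $I_p$. This gives (3.2), a contradiction. For $t\le2s-T^*(p')$, apply the same argument to the adjoint, which is the Dirichlet problem for $L^*$ with parameters $(2s-t,p',q')$. ∎

## 5. The $L^2$ estimate and the positive part of Theorem A

**Lemma 6.** *Let $D$ be a rotated $M$-Lipschitz epigraph. Let $\mathcal Rf\in H^{s,2}_{\overline D}$ be the Lax–Milgram solution of $(1+L)u=f$ in $D$. For $0<\mu<\frac12-\kappa$, and also for $\mu=\frac12$ if $\kappa=0$,*
$$\|\mathcal Rf\|_{B^{s+\mu}_{2,\infty}}\le C(L,M,\mu)\|f\|_{H^{1-s,2}} .$$

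*Proof.* For a symbol $b$, let $\mathcal R_b$ be the solution operator of the form $\langle u,v\rangle_b=\int b\,\hat u\,\overline{\hat v}$ on $H^{s,2}_{\overline D}$.

First suppose that $b$ is real and $\Lambda^{-1}\le b(\xi)(1+|\xi|^2)^{-s}\le\Lambda$. There is a cone $\Gamma$, with aperture depending only on $M$, such that $D+\Gamma\subset D$. For $u=\mathcal R_bf$ and $y\in\Gamma$, the translate $u_y=u(\cdot-y)$ is an admissible test function with the same norm as $u$. Hence
$$\|u-u_y\|_b^2=2\operatorname{Re}\langle u,u-u_y\rangle_b=2\operatorname{Re}\langle f-f_{-y},u\rangle\le C\Lambda|y|\,\|f\|_{H^{1-s,2}}^2 .$$
For $|\xi|\approx2^j$, the average of $|1-e^{-iy\cdot\xi}|^2$ over $y\in\Gamma\cap B_{2^{-j}}$ is bounded below. Therefore
$$\|\Delta_j\mathcal R_bf\|_{H^{s,2}}\le C\Lambda2^{-j/2}\|f\|_{H^{1-s,2}}.\tag{5.1}$$
This settles the case $\kappa=0$.

If $\kappa>0$, fix $1<\ell<1/(2\kappa)$ and deform the argument of the symbol:
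$$b_z=|1+a|\,e^{iz\arg(1+a)},\qquad0\le\operatorname{Re}z\le\ell .$$
Since $\ell\pi\kappa<\pi/2$, these forms are bounded and coercive, with $\Lambda=Ce^{\pi|\operatorname{Im}z|}$. Thus $z\mapsto\mathcal R_{b_z}f$ is holomorphic, with $H^{s,2}$ norm at most $Ce^{\pi|\operatorname{Im}z|}\|f\|_{H^{-s,2}}$.

On the line $\operatorname{Re}z=0$ the symbol $b_z$ is positive, so (5.1) applies. Also $b_1=1+a$. The three lines theorem, applied to $e^{z^2}\Delta_j\mathcal R_{b_z}f$, gives
$$\|\Delta_j\mathcal Rf\|_{H^{s,2}}\le C2^{-\frac j2(1-1/\ell)}\|f\|_{H^{1-s,2}} .$$
Take $\ell$ close to $1/(2\kappa)$. ∎

The operator $\mathcal R$ is the $1$-resolvent of the process killed on leaving $D$ [Os]. Let $U=D\cap B(z,1)$, let $w=G_U1$, and let $f\ge1_{B(z,1)}$ be a fixed smooth bump. The resolvent identity gives
$$w(x)=\mathbb E_x\int_0^{\tau_U}e^{-\theta}(1+w)(X_\theta)\,d\theta\le C\,\mathcal Rf(x).$$
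By Lemmas 3 and 6,
$$\|w\|_{L^2(\{d\le h\})}\le Ch^{s+\mu}.\tag{5.2}$$
If $s+\mu>n/2$, Sobolev embedding also gives $w\le Cd^{s+\mu-n/2}$. Rescaling boundary charts, we conclude that every bounded Lipschitz domain satisfies
$$T(2)\ge\gamma+\tfrac12,\qquad T(\infty)\ge\gamma+\tfrac12-\tfrac N2 .\tag{5.3}$$
When $N=1+2\gamma$, the second inequality is strict, by Lemma 2.

It is also strict for $L=(-\Delta)^s$, $n=2$, $s>\frac12$. For this we use the following facts [BB, Mi]. The sector $C_\omega$ of half-opening $\omega<\pi$ carries a positive, locally bounded function $u_\omega$ that vanishes outside $C_\omega$ and has the mean value property on its bounded open subsets. It is homogeneous of a degree $\beta_\omega\in(0,2s)$. For $s\ge\frac12$, this degree decreases strictly to $s-\frac12$ as $\omega\uparrow\pi$.

The process jumps from $B_4$ into a fixed ball in $C_\omega\setminus B_5$ at a rate bounded below. So $G_{C_\omega\cap B_4}1\le Cu_\omega\le C|x|^{\beta_\omega}$. Near each boundary point, $\Omega$ lies in a copy of a fixed $C_\omega$ with its vertex at that point. Hence $T(\infty)\ge\beta_\omega>s-\frac12$.

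**Proof of Theorem A(1).** We have $|B(z,r)\cap\{0<d\le h\}|\lesssim r^{n-1}h$. By Hölder's inequality,
$$T(p)-1/p\ \text{ is nonincreasing in }p.\tag{5.4}$$
So (5.3) gives $T(p)\ge\gamma+1/p$ for $p\le2$. For $p>2$, concavity gives $T(p)\ge\gamma+\frac12+N\sigma$, with strict inequality outside the stated exceptional case.

Thus (H1) and (H2) imply $t<T(p)$. These conditions are invariant under $(L,t,p)\mapsto(L^*,2s-t,p')$, so $t\in I_p$. Apply Theorem B. ∎

On convex or $C^1$ domains, Lemma 2 gives $T(\infty)\ge\gamma$. By (5.4), $T(p)\ge\gamma+1/p$ for all $p$, and likewise for $T^*$. This proves sufficiency in Theorem A(3).

## 6. Sharpness

By Theorem B(2) and duality, it suffices to prove upper bounds for $T(p)$.

**Condition (H1).** Suppose that $\partial\Omega$ is differentiable at a point with inner normal $e$. Given $\epsilon>0$, blow up at that point until, in $B_2$, the domain lies between $\{x\cdot e>\epsilon\}$ and $\{x\cdot e>-\epsilon\}$. By (2.4) and Lemma 1, applied in the smaller half-space,
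$$w_{0,1}\ge c\,(x\cdot e-\epsilon)_+^{\gamma_e}\quad\text{on }B_{1/2}.$$
Hence $\|w_{0,1}\|_{L^p(\{d\le4\epsilon\})}\ge c\epsilon^{\gamma_e+1/p}$, and so
$$T(p)\le\gamma_e+1/p.\tag{6.1}$$
For symmetric $L$ we have $\gamma_e=s$. On a bounded $C^1$ domain every $e$ occurs as a normal. This proves the necessity of (H1) in Theorem A(2) and (3).

**Condition (H2) for $L=(-\Delta)^s$, $n=2$, $s\ge\frac12$.** For $\Omega=C_\omega\cap B_2$, Lemma 1 gives $w_{0,1}\ge cu_\omega$ on $B_{1/2}$. Hence $T(p)\le\beta_\omega+2/p$. As $\omega\uparrow\pi$, this bound tends to $s+\frac12+2\sigma$.

**Condition (H2) for symmetric $L$ and $n>1+2s$.** Let $0<\alpha<n-1-2s$. Take a compact Ahlfors $\alpha$-regular set $E\subset\{|x'|<\frac14\}$ in $\mathbb R^{n-1}$, and put
$$D_M=\{x_n>-M\operatorname{dist}(x',E)\}.$$
Let $c_1=\mathbb P_0(e_n\cdot X_1\ge1)>0$, and fix $\Lambda\ge2$. We claim that, for $M$ large, all $r\le1$ and all $x$ with $x_n\ge r$,
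$$\mathbb P_x\big(\tau_{D_M}>(\Lambda r)^{2s},\ \ e_n\cdot X_{(\Lambda r)^{2s}}\ge\Lambda r\big)\ge c_1/2.\tag{6.2}$$

Rescale to $r=1$; the covering bounds for $E$ are unchanged. The second event in (6.2) has probability at least $c_1$. Choose $\eta$ small and $K$ large so that, outside an event of probability $c_1/4$, the path stays in $B(x,1)$ until time $\eta$ and in $B(x,K)$ until time $\Lambda^{2s}$. Note that $B(x,1)\subset D_M$.

With $\rho=K/M$, the set $B(x,K)\setminus D_M$ is covered by $C_K\rho^{-\alpha-1}$ balls $B$ of radius $\rho$. After hitting $B$, the process stays in $2B$ for time $c\rho^{2s}$ with probability at least $\frac12$. So the probability of hitting $B$ during $[\eta,\Lambda^{2s}]$ is at most
$$C\rho^{-2s}\int_\eta^{\Lambda^{2s}+1}\mathbb P_x(X_\theta\in2B)\,d\theta\le C_\eta\rho^{n-2s}.$$
Since $n-2s>\alpha+1$, the sum over the balls is below $c_1/4$ for large $M$. This proves (6.2).

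Let $h=\Lambda^{-j}$ and $\epsilon=\log(2/c_1)/\log\Lambda$. Iterating (6.2) gives $\mathbb P_x(\tau_{D_M}>1)\ge h^\epsilon$ whenever $x_n\ge h$. On the other hand, with $U=D_M\cap B_1$ and $x\in B_{1/2}$, (2.5) gives
$$\mathbb P_x(\tau_{D_M}>1)\le\mathbb P_x(\tau_U>1)+\mathbb P_x(X_{\tau_U}\notin B_1)\le Cw_{0,1}(x).$$
The set $\{\operatorname{dist}(x',E)<h,\ h\le x_n\le2h\}$ has measure at least $ch^{n-\alpha}$ and lies in $\{d\le3h\}$. So the bounded Lipschitz domain $D_M\cap\{|x'|<3,\ x_n<3\}$ satisfies
$$T(p)\le\epsilon+(n-\alpha)/p.$$
For $\Lambda$ large and $\alpha$ near $n-1-2s$, this is arbitrarily close to $(1+2s)/p=s+\frac12+N\sigma$. The proof of Theorem A is complete. ∎

## 7. Proof of Theorem C

We prove that, for $\varepsilon\le\ell$,
$$\operatorname{avg}_Qk_\varepsilon^2\le Ck_\ell(x_Q)^2,\qquad\operatorname{avg}_Qk_\varepsilon\ge c\,k_\ell(x_Q).\tag{7.1}$$
On cubes of side less than $\varepsilon$, the function $k_\varepsilon$ is comparable to a constant, by Harnack's inequality. So (7.1) gives a reverse Hölder inequality with exponent $2$ on all subcubes, uniformly in $\varepsilon$. Gehring's lemma then yields $p_0>2$ and the stated estimate.

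The consequence for $I_p$ follows by applying that estimate to $u(x)=\mathbb P_x(X_{\tau_U}\notin B_1)$, where $U=D\cap B_1$. By (2.5), this function dominates $c\,G_U1$ near the origin. Integrating in $\varepsilon$ and rescaling gives $T(p_0)\ge s+1/p_0$. Then (5.4) and (6.1) give $T(p)=s+1/p$ for $p\le p_0$.

To prove (7.1), translate, rescale and normalize so that $\ell=1$, $x_Q=0$ and $k_1(0)=1$. The hypotheses then hold in $B_K$ for a large $K=K(n,M)$. We may assume $\varepsilon<\frac14$.

The first inequality in (7.1) is the square estimate of [CFR]. It also follows from Section 5. Indeed, the boundary Harnack principle [Bo] and (2.5) give $u\le CG_{D\cap B_K}1$ on $B_{K/4}$. Now use (5.2) with $\mu=\frac12$, and Harnack's inequality.

The second inequality is the new point. Fix $\chi\in C_c^\infty(Q)$ with $\int\chi^2=1$. By Jensen's inequality, it suffices to show
$$\int\chi^2\log k_\varepsilon\,dx'\ge-C.\tag{7.2}$$

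**Step 1: extension and flattening.** Let $\tilde u(x,y)$ be the Caffarelli–Silvestre extension of $u$ [CS], and write $m=y^{1-2s}$. Let $\phi_\rho$ be the mollification of $\phi$ by an even, compactly supported kernel at scale $c\rho$. Take $c$ so small that $|\partial_\rho\phi_\rho|\le\frac12$.

Use coordinates $(x',z,y)$ with $z=\rho\cos\omega$, $y=\rho\sin\omega$ and $0<\omega<\pi$. Put
$$v(x',z,y)=\tilde u\big(x',\,z+\phi_\rho(x'),\,y\big).$$
This change of variables is bi-Lipschitz. For $x'\in Q$ and $\rho\le2$, the function $v$ is a positive solution of $\operatorname{div}(m\mathbf A\nabla v)=0$, with zero conormal derivative on $\{\omega=0\}$.

The matrix $\mathbf A$ is symmetric and uniformly elliptic. It is a smooth function of $P=\nabla\phi_\rho(x')$, of $\partial_\rho\phi_\rho$ and of $\omega$. When $\partial_\rho\phi_\rho=0$ it equals $\mathbf A_P$, where
$$\mathbf A_P\xi\cdot\xi=|\xi'-P\xi_z|^2+\xi_z^2+\xi_y^2.$$
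The even reflection of $\tilde u$ solves the equation away from $D^c\times\{0\}$. So Harnack's inequality and the interior gradient estimate [CSS] give
$$|\nabla\log v|\le\frac C{\rho(\pi-\omega)}.\tag{7.3}$$

**Step 2: the flat model.** For constant $P$, put
$$R=\big(z^2+(1+|P|^2)y^2\big)^{1/2},\qquad U=(z+R)^s,\qquad V=c_PU/R .$$
Here $U$ is the standard half-space solution of $\operatorname{div}(m\mathbf A_P\nabla U)=0$. The function $V$ is a multiple of $\partial_zU$, so it is also a solution. Set
$$W_P=UV,\qquad J_P=m\mathbf A_P(U\nabla V-V\nabla U)=c_P\,mU^2\mathbf A_P\nabla(1/R).$$
The $(z,y)$ part of $\mathbf A_P\nabla(1/R)$ is $-(1+|P|^2)R^{-3}(z,y)$, which is radial. So, in the orthonormal frame of the coordinates $(x',\rho,\omega)$,
$$J_P=\rho^{-1}\big(b_P(\omega),\,-j_P(\omega),\,0\big).$$
Choose $c_P>0$ so that $\int_0^\pi j_P\,d\omega=1$.

The function $W_P$ is $\rho^{2s-1}(\pi-\omega)^{4s}$ times a smooth positive function of $(P,\omega)$. The functions $b_P$, $j_P$ and their $P$-derivatives are $O(\omega^{1-2s}(\pi-\omega)^{1+2s})$.

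**Step 3: a divergence-free field.** Now let $P=\nabla\phi_\rho(x')$ vary. Put $W=W_P$ and
$$J=\rho^{-1}\Big(\partial_\rho(\rho b_P),\ \ -j_P-\rho\operatorname{div}_{x'}b_P,\ \ \rho\,\partial_\rho\!\int_0^\omega j_P\Big).$$
The formula
$$\operatorname{div}J=\operatorname{div}_{x'}J^{x'}+\rho^{-1}\partial_\rho(\rho J^\rho)+\rho^{-1}\partial_\omega J^\omega$$
shows that $\operatorname{div}J=0$. By the normalization of $j_P$, the component $J^\omega$ vanishes at $\omega=0$ and at $\omega=\pi$. Moreover $|J|\lesssim mW/\rho$, and $mW\approx\omega^{1-2s}(\pi-\omega)^{1+2s}$. Define
$$Z=\frac{\nabla W-m^{-1}\mathbf A^{-1}J}{2W},\qquad\text{so that}\qquad|Z|\lesssim\frac1{\rho(\pi-\omega)} .$$

Let $\zeta=\chi(x')\psi(\rho)$, where $\psi$ is supported in $[\varepsilon,2]$, equals $1$ on $[2\varepsilon,1]$, and satisfies $|\psi'|\lesssim1/\rho$. Test the equation with $\zeta^2W/v$. By (7.3), all integrals converge and there is no boundary term at $\omega=\pi$. Writing $|\xi|_{\mathbf A}^2=\mathbf A\xi\cdot\xi$, we obtain
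$$\int m\mathbf A\nabla(\zeta^2W)\cdot\nabla\log v=\int m\zeta^2W|\nabla\log v|_{\mathbf A}^2 .$$
Substitute $m\mathbf A\nabla(\zeta^2W)=\zeta^2J+2m\zeta W\mathbf A(\zeta Z+\nabla\zeta)$ and complete the square:
$$\int\zeta^2J\cdot\nabla\log v\ \ge\ -\int mW|\zeta Z+\nabla\zeta|_{\mathbf A}^2\ =\ -\int\zeta^2mW|Z|_{\mathbf A}^2+O(1).\tag{7.4}$$
Here and below, $O(1)$ is uniform in $\varepsilon$. We used $|\nabla\zeta|\lesssim1+\rho^{-1}1_{[\varepsilon,2\varepsilon]}(\rho)$.

**Step 4: the left side of (7.4).** It equals $-\int\log v\;J\cdot\nabla(\zeta^2)$. By (7.3),
$$|\log v|\lesssim1+|\log\rho|+|\log(\pi-\omega)|.$$
So the terms in which the derivative falls on $\chi$, or on $\psi$ in $[1,2]$, are $O(1)$. What remains is
$$\int\chi^2\int_\varepsilon^{2\varepsilon}(\psi^2)'\int_0^\pi\big(j_P+\rho\operatorname{div}_{x'}b_P\big)\log v\ d\omega\,d\rho\,dx'.$$
The term containing $b_P$ is $O(1)$, by integration by parts in $x'$ and (7.3). For $\rho\in[\varepsilon,2\varepsilon]$, (7.3) also gives
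$$\log v=\log\big(\varepsilon^sk_\varepsilon(x')\big)+O\big(1+|\log(\pi-\omega)|\big).$$
Therefore the left side of (7.4) equals
$$\int\chi^2\log k_\varepsilon\,dx'-s\log(1/\varepsilon)+O(1).\tag{7.5}$$

**Step 5: the right side of (7.4).** Put $\mathcal E=(\partial_\rho\phi_\rho,\ \rho\nabla_{x'}P,\ \rho\partial_\rho P)$, which is bounded. Then
$$\int\zeta^2mW|Z|^2_{\mathbf A}=\iint\zeta^2\,\Phi(P,\mathcal E)\,\frac{d\rho}\rho\,dx',\qquad\Phi=\int_0^\pi mW|\rho Z|_{\mathbf A}^2\,d\omega .$$
The function $\Phi$ is smooth in $(P,\mathcal E)$, because its integrand and the derivatives of the integrand are $O(\omega^{1-2s}(\pi-\omega)^{2s-1})$.

When $\mathcal E=0$ we are in the flat model. There $Z=\nabla\log U$ and
$$mW|Z|_{\mathbf A_P}^2=\operatorname{div}(mV\mathbf A_P\nabla U)-J_P\cdot\nabla\log U .$$
The field $mV\mathbf A_P\nabla U$ is independent of $x'$, is homogeneous of degree $-1$, and has no flux through $\omega=0$ or $\omega=\pi$. So its divergence has zero integral in $\omega$. Also $-J_P\cdot\nabla\log U=sj_P/\rho^2$. Hence $\Phi(P,0)=s$, and
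$$\Phi(P,\mathcal E)=s+F(P)\cdot\mathcal E+O(|\mathcal E|^2)$$
for a smooth function $F$.

Call $e(x',\rho)$ an *error term* if it is a finite sum of functions $\lambda_\rho*\partial_i\phi$, where $\lambda\in C_c^\infty(\mathbb R^{n-1})$ has mean zero and $\lambda_\rho=\rho^{1-n}\lambda(\cdot/\rho)$. All components of $\mathcal E$ are error terms; for $\partial_\rho\phi_\rho$ this uses that the mollifier is even. Error terms are bounded, and Plancherel's theorem gives
$$\int_Q\int_0^2|e|^2\,\frac{d\rho}\rho\,dx'\le C.\tag{7.6}$$
This controls the quadratic remainder.

For the linear term, write each mean-zero kernel as the divergence of a compactly supported field. Then $e/\rho=\operatorname{div}_{x'}B$, where the components of $\rho\partial_\rho B$ are again error terms. Consequently
$$\frac e\rho=\partial_\rho e-\operatorname{div}_{x'}(\rho\partial_\rho B).$$
Insert this identity into $\iint\zeta^2F(P)\cdot\mathcal E\,\frac{d\rho}\rho\,dx'$ and integrate by parts. Derivatives falling on $\zeta^2$ contribute $O(1)$. Derivatives falling on $F(P)$ are $O(|\mathcal E|/\rho)$, so they contribute $O(1)$ by (7.6). We conclude that
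$$\int\zeta^2mW|Z|_{\mathbf A}^2=s\log(1/\varepsilon)+O(1).$$
Together with (7.4) and (7.5), this proves (7.2). ∎
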